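\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cone}{\mathcal{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}

\title[Minimal surfaces like the Lagrangian catenoid and Scherk's tower]{Minimal surfaces in $\mathbb{R}^N$ like the Lagrangian catenoid and Scherk's tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study connected orientable minimal surfaces in $\R^N$ with density two at infinity, in any codimension and with no restriction on the topology. We prove that if such a surface stays within bounded distance of a tangent cone at infinity, as a surface with two embedded planar ends does, then it is a complex hyperbola or belongs to an explicit two-parameter family of Scherk towers in $\R^4$. No symmetry is assumed. As a consequence, the Meeks--Wolf uniqueness theorem for Scherk's singly periodic surface extends to every codimension. The proof also shows that the genus is zero whenever it is finite.
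\end{abstract}

\maketitle

\section{\textbf{Introduction}}
The Lagrangian catenoid is the complex curve
\begin{align*}
\{(z,w)\in\C^2\ |\ zw=1\}.
\end{align*}
Its area grows like that of two planes, and it stays within bounded distance of the two coordinate planes. For surfaces of finite total curvature, these two properties amount to having two embedded planar ends. However, they make sense whatever the topology is, and Scherk's singly periodic surface, which has infinite genus, shares them. In this paper we determine all orientable minimal surfaces with this behavior.

In $\R^3$ the picture is complete. Schoen \cite{Sc} characterized the catenoid by its two embedded ends. Meeks and Wolf \cite{MW} proved that a connected minimal surface with density less than three and infinite symmetry group is a plane, a catenoid or a Scherk surface. Recently Bi \cite{Bi} removed the symmetry assumption at density two. These proofs use Alexandrov reflection, which is not available in higher codimension.

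For $N\geq4$, Hoffman and Osserman \cite{HO} classified the annuli of total curvature $-4\pi$. Jaehoon Lee \cite{L1} showed that a surface with two embedded planar ends cannot have genus one (see also Lamm and Sch\"atzle \cite{LS}). He also excluded hyperelliptic surfaces of genus $\neq4$ whose ends are placed like those of the Lagrangian catenoid. Jooho Lee \cite{L2} proved that a stationary integral cycle asymptotic to a calibrated pair of transverse planes is calibrated, which settles that position of the ends in every genus. Edelen, Franco Reyna and Minter \cite{EFM} showed that area-minimizing surfaces of density two are planar or complex conics.

We assume neither minimality of area, nor finite topology, nor symmetry. Let $M\subset\R^N$ be a connected, orientable, properly immersed minimal surface with density two at infinity. Our main result (Theorem \ref{main}) is that \emph{if $M$ lies within bounded distance of one of its tangent cones at infinity, then, up to similarity, $M$ is a complex hyperbola $w=az+1/z$ or one of the Scherk towers \eqref{scherk} in $\R^4$}. It follows that the plane and these towers are the only connected orientable singly periodic minimal surfaces of density less than three, in any codimension (Corollary \ref{MWcor}). On the way we treat finite total curvature, with logarithmic growth allowed (Theorem \ref{finite}). This contains the nonexistence theorems of \cite{L1} with no condition on the genus, the conformal type or the position of the ends.

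We do not obtain the full analogue of Bi's theorem. For $N\geq4$, we have not excluded surfaces of infinite genus whose distance from every tangent cone is unbounded (Remark \ref{open}).

The proof works with pairs of points. If $\phi$ is the Weierstrass data of the immersion $X$, then $X(p)-X(q)$ is a branched minimal surface on the complex curve $\phi(p)\cdot\phi(q)=0$. In $\R^3$ this is a case of the addition of minimal surfaces along equal normals, due to Rosenberg and Toubiana \cite{RT}. We apply the monotonicity formula to this auxiliary surface. When the density is two, its total monotonicity defect reduces to a term at infinity. The main difficulty is to show that this term vanishes in infinite genus. For this we use a conserved flux along the axis of the cone, together with first variation identities in the spirit of Simon's work on cylindrical cones \cite{Si}.

Section \ref{density} collects basic facts on density two and lists the model surfaces. Section \ref{pairs} contains the two-point identity, and Section \ref{wings} the estimates at infinity. The classification is proved in Section \ref{class}. In Section \ref{examples} we verify that all the Scherk towers exist.

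The dot denotes the complex bilinear product on $\C^N$, and $\perp$ denotes projection to the normal space of the surface. We put $dd^c=\frac{i}{\pi}\partial\bar\partial$, so that $dd^c\log|z|=\delta_0$.

\section{\textbf{Surfaces of density two}}\label{density}
\subsection{Monotonicity}
Let $\Sigma$ be a connected Riemann surface and $X:\Sigma\to\R^N$ a proper conformal minimal immersion with image $M$. Its \emph{density} is
\begin{align*}
\Theta(M)=\lim_{r\to\infty}\frac{\Area(X^{-1}(B_r))}{\pi r^2}.
\end{align*}
The Weierstrass data $\phi=2\partial X$ is a nowhere vanishing $\C^N$-valued holomorphic 1-form with $\phi\cdot\phi=0$. We write
\begin{align*}
\Omega=-\frac{1}{2\pi}K\,dA=dd^c\log|\phi|.
\end{align*}
Unless stated otherwise, $\Theta(M)=2$. Then $M$ is not a plane, so $\Omega\neq0$. Since the area growth is quadratic, bounded harmonic functions on $\Sigma$ are constant.

A map will be called \emph{planar} if its image lies in an affine 2-plane. If $Z$ is a nonconstant conformal harmonic map from a connected Riemann surface, possibly branched, then
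\begin{align}\label{jensen}
dd^c\log|Z|=\sum_{Z(x)=0}\operatorname{ord}_x(Z)\,\delta_x+\frac{|Z^\perp|^2}{\pi|Z|^4}\,dA_Z .
\end{align}
The last term vanishes identically only if $Z$ maps into a 2-plane through the origin. Indeed, differentiating $Z^\perp=0$ shows that the trace-free second fundamental form has a kernel, so it vanishes.

By the monotonicity formula, $dd^c\log|X-a|$ has total mass 2 for every $a\in\R^N$. Hence $X$ is an embedding, and for each $q\in\Sigma$,
\begin{align}\label{mu}
\mu_q=\frac{|(X-X(q))^\perp|^2}{\pi|X-X(q)|^4}\,dA
\end{align}
is a \emph{probability} measure on $\Sigma$. The area ratio of $M$ in $B_r(X(q))$ equals $1+\mu_q(B_r(X(q)))$.

\begin{lem}\label{inj}
A nonplanar conformal harmonic map $Z:\Sigma\to\R^k$ with $|Z|\leq C(1+|X|)$ is injective.
\end{lem}
\begin{proof}
Fix $q\in\Sigma$ and $a\notin M$. Let $u=\log|X-a|$ and $w_j=\max\{\log|Z-Z(q)|,-j\}$. Take $0<\lambda<1$ and a relatively compact open set $U$. For large $A$, the subharmonic function $\max\{\lambda w_j+A,u\}$ equals $\lambda w_j+A$ on $U$ and equals $u$ outside a compact set. Its total mass is therefore 2, and $\lambda\,dd^cw_j(U)\leq2$. Letting $j\to\infty$ and $\lambda\to1$, we see that $dd^c\log|Z-Z(q)|$ has mass at most 2. The last term of \eqref{jensen} is nonzero, so $q$ is the only zero of $Z-Z(q)$.
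\end{proof}

\subsection{Planar asymptotics}
A \emph{tangent cone at infinity} is a varifold limit of $r_k^{-1}M$ with $r_k\to\infty$.

\begin{lem}\label{cones}
Let $\cone$ be a tangent cone at infinity of a proper minimal immersion of finite density $\Theta$.
\begin{itemize}
\item[(1)] If $\Theta<2$, then $\cone$ is a plane of multiplicity one.
\item[(2)] If $\cone$ is invariant under translations along a line, then $\Theta$ is an integer.
\item[(3)] If $\Theta=2$, then $\cone$ is a double plane, or two planes meeting only at $0$, or the union of four distinct half-planes
\begin{align}\label{half}
H_j=\{xu_j+te\ |\ x\geq0,\ t\in\R\},\qquad |e|=|u_j|=1,\quad u_j\perp e,\quad \sum_{j=1}^4u_j=0.
\end{align}
\end{itemize}
\end{lem}
\begin{proof}
The link of $\cone$ is a finite geodesic net with integer multiplicities \cite{AA}. A limit of minimal surfaces without boundary is a cycle modulo 2 \cite{Wh}, so the multiplicities at each vertex have an even sum. Thus the density of $\cone$ at each nonzero point is an integer, which gives (2). This integer is at most $\Theta$. If it is always 1, the link is a disjoint union of great circles. If it equals $\Theta=2$ somewhere, then $\cone$ is invariant along a line and consists of four balanced half-planes. If two of these coincide, $\cone$ is a double plane.
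\end{proof}

\begin{Def}
We say that $M$ has \emph{planar asymptotics} if it lies within bounded distance of one of its tangent cones at infinity.
\end{Def}

A surface with two embedded planar ends in the sense of \cite{L1} has density two and planar asymptotics. The following are the model surfaces.

\begin{Ex}
The \emph{hyperbolas} $w=az+1/z$ ($a\in\C$) and the \emph{parabola} $w=z^2$ are complex curves of density two in $\C^2$. The \emph{Hoffman--Osserman annuli} \cite[Proposition 6.6]{HO} are
\begin{align}\label{HOeq}
X(\zeta)=\re\Big(u\zeta+\frac{v}{\zeta}\Big)+b\log|\zeta|,\qquad u\cdot u=v\cdot v=u\cdot b=v\cdot b=0,\quad b\cdot b=2u\cdot v,
\end{align}
where $u,v\in\C^N\setminus\{0\}$ and $b\in\R^N\setminus\{0\}$. They include the catenoid. Among all these surfaces, only the hyperbolas have planar asymptotics.
\end{Ex}

\begin{Ex}
Let $e,u_1,\dots,u_4$ be as in \eqref{half}, with $u_1\neq-u_2$ and $u_1\neq-u_4$. The associated \emph{Scherk tower} is the image of the multivalued map
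\begin{align}\label{scherk}
X(\zeta)=\sum_{j=1}^3\Big(-\log|\zeta-\zeta_j|\,u_j+(-1)^j\arg(\zeta-\zeta_j)\,e\Big),
\end{align}
where $\zeta_1=0$, $\zeta_2=\frac{1+u_1\cdot u_2}{1-u_1\cdot u_3}$ and $\zeta_3=1$. It lies in a copy of $\R^4$. For $u_3=-u_1$ it is Scherk's singly periodic surface in $\R^3$.
\end{Ex}

\section{\textbf{Lemmas on the Weierstrass data}}\label{pairs}
On $\Sigma\times\Sigma$, with diagonal $D$, consider
\begin{align*}
Y(p,q)=X(p)-X(q),\qquad Q(p,q)=\phi(p)\cdot\phi(q),\qquad \widehat Q=\frac{|Q(p,q)|}{|\phi(p)||\phi(q)|}\leq1.
\end{align*}
In a local coordinate $Q=-\frac12(\phi(p)-\phi(q))^2$, so $Q$ vanishes at least to second order along $D$. If $Q\not\equiv0$, then
\begin{align*}
E=\operatorname{div}Q-2D
\end{align*}
is an effective divisor. The aim of this section is to find conditions that determine $E$.

\begin{lem}\label{split}
Suppose that $Q\not\equiv0$ and that $v\cdot\phi\equiv0$ for some $v\neq0$ with $v\cdot v=0$. Let $Z$ be the projection of $X$ to the orthogonal complement of the plane $\Pi$ spanned by $\re v$ and $\im v$. Then $Z$ is conformal, harmonic, nonplanar and injective.
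\end{lem}
\begin{proof}
The $\Pi$-component of $\phi$ is a multiple of $v$. Hence the data $\phi_Z$ of $Z$ satisfies $\phi_Z(p)\cdot\phi_Z(q)=Q(p,q)$, and $Z$ is conformal. If $Z$ were planar, $\phi_Z$ would be a multiple of a fixed null vector, and $Q\equiv0$. Now apply Lemma \ref{inj}.
\end{proof}

Let $\omega=dd^c\log|Y|$ on the complement of $D$. Since $Y$ is pluriharmonic, $|\omega|\leq C|Y|^{-2}$ in the product metric.

\begin{lem}\label{form}
Near $D$, the form $\omega$ has local potentials of class $C^{1,1}$. Define its restriction to a complex curve by pulling back local potentials to the normalization. Then:
\begin{itemize}
\item[(1)] $\omega$ restricts to $\mu_p$ on $\{p\}\times\Sigma$, to $\mu_q$ on $\Sigma\times\{q\}$, and to $\Omega$ on $D$.
\item[(2)] If $\Gamma\neq D$ is an irreducible curve on which $Q=0$, then $\omega|_\Gamma\geq0$. If $\omega|_\Gamma=0$, then $Y|_\Gamma$ is constant or maps into a 2-plane through the origin.
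\end{itemize}
\end{lem}
\begin{proof}
Write $X=\re F$ locally, with $F$ holomorphic, and put $W=F(z)-F(z')$. Then $W\cdot W$ is the double integral of $F'(a)\cdot F'(b)$ over $a,b\in[z',z]$. It is therefore of the form $(z-z')^4k(z,z')$ with $k$ holomorphic. Hence
\begin{align*}
\frac{2|Y|^2}{|z-z'|^2}=\Big|\frac{W}{z-z'}\Big|^2+\re\Big(k\,\frac{(z-z')^3}{\bar z-\bar z'}\Big).
\end{align*}
This function is $C^{1,1}$ and equals $|F'|^2>0$ on $D$. So $\log(|Y|/|z-z'|)$ is a $C^{1,1}$ potential, and $\omega|_D=\Omega$. The restriction of $\omega$ to any curve has locally bounded density, so it has no atoms. The rest of (1) now follows from \eqref{jensen}.

On $\Gamma$ we have $4\,\partial Y\cdot\partial Y=-2Q=0$. Thus $Y|_\Gamma$ is conformal and harmonic, and (2) also follows from \eqref{jensen}.
\end{proof}

We call $X$ \emph{nondegenerate at infinity} if $v\cdot\phi\not\equiv0$ for every limit $v$ of the unit vectors $\phi(q)/|\phi(q)|$ as $q$ leaves every compact set. These vectors are defined up to a phase. Nondegeneracy implies $Q\not\equiv0$. The limits $v$ form a compact set, and $v\mapsto\log|v\cdot\phi|$ is continuous into $L^1_{\rm loc}$ wherever $v\cdot\phi\not\equiv0$. So for each compact $A\subset\Sigma$,
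\begin{align}\label{logbound}
\int_A|\log\widehat Q(p,q)|\,dA(p)\leq C_A\quad\text{for all $q$ outside a compact set.}
\end{align}
For a function $\chi$ on $\Sigma$, define
\begin{align*}
P\chi(q)=\int\chi\,d\mu_q,\qquad I(\chi)=\int_\Sigma(P\chi-\chi)\,\Omega .
\end{align*}

\begin{lem}\label{identity}
Let $X$ be nondegenerate at infinity.
\begin{itemize}
\item[(1)] The function $V(p)=\int\log\widehat Q(p,q)\,d\mu_p(q)$ is nonpositive and locally integrable. For every nonnegative $\chi\in C_c^\infty(\Sigma)$,
\begin{align}\label{key}
\int_E\chi(p)\,\omega=\int_\Sigma V\,dd^c\chi+I(\chi).
\end{align}
\item[(2)] If $E=0$, then $M$ has finite total curvature.
\end{itemize}
\end{lem}
\begin{proof}
For $p$ in a compact set, the density of $\mu_p$ is locally bounded. Far away it is at most $C(1+|X^\perp|^2)/|X|^4$, which is integrable at infinity by monotonicity. Together with \eqref{logbound} and the local integrability of $\log\widehat Q$, this gives $V\in L^1_{\rm loc}$.

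Let $\Omega_p$ and $\Omega_q$ be the pullbacks of $\Omega$ by the two projections. The Poincar\'e--Lelong formula \cite{GH} says that $dd^c\log\widehat Q=[\operatorname{div}Q]-\Omega_p-\Omega_q$. So for $f\in C_c^\infty(\Sigma\times\Sigma)$,
\begin{align}\label{PL}
\int_{\operatorname{div}Q}f\omega=\int\log\widehat Q\;dd^cf\wedge\omega+\int f\,(\Omega_p+\Omega_q)\wedge\omega .
\end{align}
To justify this for our $\omega$, use a smooth metric on $\mathcal O(D)$ to write $\omega=\omega_0+dd^cw$, with $\omega_0$ smooth and closed and $w\in C^{1,1}_{\rm loc}$. Approximate $w$ locally uniformly by smooth functions whose second derivatives are locally bounded and converge almost everywhere. Both sides of \eqref{PL} pass to the limit.

Take $f=\chi(p)\eta(q)$, where $\eta=\eta_0(|X|/S)$ and $\eta_0$ decreases from 1 to 0 on $[1,2]$. By Lemma \ref{form}(1),
\begin{align*}
\int_Ef\omega+2\int\chi\eta\,\Omega=\int\log\widehat Q\;dd^cf\wedge\omega+\int\chi\,P\eta\,\Omega+\int\eta\,P\chi\,\Omega .
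\end{align*}
Let $S\to\infty$. We have $|d\eta|\leq C/S$ and $|dd^c\eta|\leq C/S^2$. Hence the terms of $dd^cf\wedge\omega$ containing a derivative of $\eta$ are $O(S^{-3})$, and $q$ ranges there over a set of area $O(S^2)$. By \eqref{logbound} their contribution tends to zero. The remaining term tends to $\int V\,dd^c\chi$. Since each $\mu_p$ has mass one, $P\eta$ increases to 1. Monotone convergence now gives \eqref{key}.

If $E=0$, then $Q(p,\cdot)$ has just one zero, of order two, and
\begin{align*}
2\eta(p)-\int\eta\,\Omega=\int\log\widehat Q(p,\cdot)\,dd^c\eta .
\end{align*}
Averaging over $p$ in a disc and using \eqref{logbound}, we find that $\int\eta\,\Omega$ is bounded as $S\to\infty$.
\end{proof}

A \emph{period} of $M$ is a vector $T\neq0$ such that $X\circ\tau=X+T$ for a holomorphic automorphism $\tau$ of $\Sigma$. Fix a smooth nonincreasing function $\Psi$ with $\Psi=1$ on $(-\infty,0]$ and $\Psi=0$ on $[1,\infty)$.

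\begin{prop}\label{rigid}
Let $X$ be nondegenerate at infinity. Suppose that there is a smooth function $G$ on $\Sigma$, tending to $+\infty$ at infinity and superharmonic outside a compact set, such that the cutoffs $\psi_R=\Psi(G-\log R)$ satisfy
\begin{align}\label{cond}
\int_{R_0}^RI(\psi_s)\,\frac{ds}{s}=o(\log R)\qquad(R\to\infty)
\end{align}
for all large $R_0$. Then for every $p$, the form $Q(p,\cdot)$ has a zero of order exactly two at $p$. It vanishes at $q\neq p$ only if $X(p)-X(q)$ is a period.
\end{prop}
\begin{proof}
Take $R_0$ so large that $G$ is superharmonic on $\{G>\log R_0\}$, and put $\chi_R=\int_{R_0}^R\psi_s\,ds/s$. On $\{G>\log R_0+1\}$ this is a convex nonincreasing function of $G$, so it is subharmonic. On the compact complement of this set, $dd^c\chi_R$ does not depend on $R$ for large $R$. Since $V\leq0$, the integral $\int V\,dd^c\chi_R$ is bounded above. So \eqref{key} and \eqref{cond} give
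\begin{align*}
\int_E\chi_R(p)\,\omega\leq o(\log R).
\end{align*}
By Lemma \ref{form}, $\omega\geq0$ on $E$. Moreover $\chi_R/\log R\to1$ pointwise. Hence $\omega$ vanishes on every component $\Gamma$ of $E$. In particular $\Gamma\neq D$, because $\Omega\neq0$.

Suppose that $Y|_\Gamma$ is not constant. Then it maps into a 2-plane $\Pi$ through the origin. So on $\Gamma$ we have $\phi(p)-\phi(q)=\alpha v$, with $\alpha$ a nonzero 1-form and $v\neq0$ a null vector of $\Pi\otimes\C$. Since $\phi(p)$ and $\phi(q)$ are both null, $v\cdot\phi(p)=v\cdot\phi(q)=0$ on $\Gamma$. One of the two projections of $\Gamma$ is nonconstant, so $v\cdot\phi\equiv0$. The map $Z$ of Lemma \ref{split} is then injective. But $Z(p)=Z(q)$ on $\Gamma$, a contradiction.

Thus $Y|_\Gamma$ is a constant $T$, and $T\neq0$ because $X$ is injective. Both projections of $\Gamma$ are nonconstant, so $M$ and $M+T$ share an open set. By analyticity they coincide. The induced isometry of $\Sigma$ is holomorphic on an open set, hence everywhere, so $T$ is a period. In particular $E$ does not meet $D$.
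\end{proof}

\section{\textbf{Lemmas on the planar asymptotics}}\label{wings}
In this section, $M$ lies within bounded distance of a tangent cone $\cone$ made of four distinct half-planes \eqref{half}. We verify the hypotheses of Proposition \ref{rigid}. Write
\begin{align*}
X=te+y,\qquad y\perp e,\qquad \rho=(1+|y|^2)^{1/2},
\end{align*}
and let $t_q$ and $\rho_q$ be the values at $q$. Constants may depend on $M$ and on fixed cutoff functions, but not on $q$, $L$, $S$ or $R$.

\begin{lem}\label{graphs}
Outside a tube around the axis $\R e$, the surface consists of four graphs $xu_j+te+h_j(x,t)$ over $\{x\geq L_0\}$, with $h_j$ orthogonal to $H_j$ and $|\nabla^kh_j|\leq Cx^{-k}$ for $k=0,1,2$. Consequently,
\begin{align}\label{basic}
|y^\perp|\leq C,\qquad|e^\perp|\leq C/\rho,\qquad\Area\{|t-a|\leq1,\ |\rho-b|\leq1\}\leq C\quad\text{for all }a,b.
\end{align}
Moreover, $X$ is nondegenerate at infinity.
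\end{lem}
\begin{proof}
Fix a small $\theta>0$, and consider the ball of radius $\theta x$ about $xu_j+te$. In the ball of twice this radius, $M$ is within bounded distance of a plane. By the compactness and constancy theorems for stationary integral varifolds, the area ratio of $M$ in the first ball is close to an integer once $x\geq L_0$, uniformly in $t$. By continuity this integer is independent of $(x,t)$. It equals 1 because $\cone$ is a tangent cone. Allard's theorem \cite{Al} gives the graphs, and the derivative bounds follow from the boundedness of $h_j$.

On the graphs, $y^\perp=(h_j-x\partial_xh_j)^\perp$ and $e^\perp=-(\partial_th_j)^\perp$. The set in \eqref{basic} is covered by boundedly many unit balls. This proves \eqref{basic}.

A linear function vanishing on $\cone$ is bounded on $M$, hence constant. So we may assume that $e,u_1,\dots,u_4$ span $\R^N$. Suppose that $v\cdot v=0$ and $v\cdot\phi\equiv0$. Along the $j$th graph the Gauss map tends to $[u_j-i\varepsilon_je]$ for a sign $\varepsilon_j$, so $v\cdot u_j=i\varepsilon_j\,v\cdot e$. If $v\cdot e=0$, then $v=0$. Otherwise we normalize $v\cdot e=1$. Then $\re v=e$, so $|\im v|=1$, and $u_j\cdot\im v=\varepsilon_j$. Thus $u_j=\pm\im v$ for all $j$, which is impossible for four distinct vectors.
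\end{proof}

The next lemma shows that the measure $|e^\perp|^2dA$ is spread along the axis with a constant positive average density.

\begin{lem}\label{tension}
There is a constant $\sigma>0$ with the following property. If $S\geq2$, and $g$ is a function on $\R$ supported in an interval of length $4S$ with $|g|\leq1$ and $|g'|\leq1/S$, then
\begin{align}\label{tens}
\int_Mg(t)|e^\perp|^2dA=\sigma\int_\R g\,dt+O(\log S).
\end{align}
\end{lem}
\begin{proof}
For $L\geq L_0$, let $M_L$ be $M$ with the parts $x>L$ of the graphs removed. On the graphs, $|\nabla t|^2dA=(1+O(x^{-2}))\,dx\,dt$. So for $g\in C_c^\infty(\R)$,
\begin{align*}
\int_{M_L}g(t)|\nabla t|^2dA=4L\int g+F(g)+O\Big(L^{-1}\int|g|\Big),
\end{align*}
where $F$ is a distribution on $\R$ independent of $L$. The function $t$ is harmonic, and its conormal derivative on $\partial M_L$ is $O(L^{-2})$. Hence $F(g')=0$ for all $g$, that is, $F(g)=-2\sigma\int g$ for some constant $\sigma$.

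Next, we compute
\begin{align*}
\dv_M(g(t)y)=g\,(|\nabla t|^2+2|e^\perp|^2)-g'\,y^\perp\cdot e^\perp .
\end{align*}
The flux of $g(t)y$ through $\partial M_L$ is $4L\int g+O(L^{-1}\int|g|)$. Also $\int_{M\setminus M_L}|g||e^\perp|^2\leq CL^{-1}\int|g|$. Combining these facts with $|y^\perp|\leq C$, we obtain
\begin{align}\label{tens2}
\Big|\int_Mg|e^\perp|^2-\sigma\int g\Big|\leq C\int_{M_L}|g'||e^\perp|+\frac CL\int|g|.
\end{align}
Taking $L=\max\{S,L_0\}$ and using \eqref{basic} gives \eqref{tens}, which extends to Lipschitz $g$ by approximation. Letting $S\to\infty$ shows that $\sigma\geq0$.

Suppose that $\sigma=0$. Let $g$ be a standard cutoff, equal to 1 on $[-S,S]$ and supported in $[-2S,2S]$. Apply \eqref{tens2} to $g^2$ with $L=\lambda S$, $\lambda\geq1$. The Cauchy--Schwarz inequality gives
\begin{align*}
\int_Mg^2|e^\perp|^2\leq C\lambda^{1/2}\Big(\int_{|t|\geq S}g^2|e^\perp|^2\Big)^{1/2}+\frac C\lambda .
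\end{align*}
The case $\lambda=1$ shows that $\int_M|e^\perp|^2<\infty$. Letting first $S\to\infty$ and then $\lambda\to\infty$, we get $e^\perp\equiv0$. Then $M$ is a minimal cylinder, hence a plane, a contradiction.
\end{proof}

We now describe $\mu_q$ at large scales. For fixed $q$, write $Y=X-X(q)$ and $s=Y\cdot e$. Fix a smooth function $\kappa$ with $\kappa=1$ on $[0,1]$ and $\kappa=0$ on $[2,\infty)$. Put $\beta(x)=\kappa(x)-\frac12x\kappa'(x)$, which has the same two properties.

\begin{lem}\label{far}
Let $S\geq2$. If $\gamma$ is a function on $\R^N$ supported in $B_{2S}\setminus B_{S/2}$, with $|\gamma|\leq1$ and $\operatorname{Lip}\gamma\leq1/S$, then
\begin{align}\label{cauchy}
\int\gamma(Y)\,d\mu_q=\frac\sigma\pi\int_\R\gamma(se)\,\frac{ds}{s^2}+O\big(\rho_q^2S^{-2}\log S\big).
\end{align}
Moreover,
\begin{align}\label{drift}
\int s\,\beta(|Y|/S)\,d\mu_q=O\big(\rho_qS^{-1}\log S\big).
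\end{align}
\end{lem}
\begin{proof}
The difference $\gamma(Y)-\gamma(se)$ vanishes for $|s|>2S$ and is bounded by $\min\{2,(\rho+\rho_q)/S\}$. So \eqref{basic} and \eqref{tens} give
\begin{align*}
\int_M\gamma(Y)|e^\perp|^2dA=\sigma\int_\R\gamma(se)\,ds+O(\rho_q\log S).
\end{align*}
From \eqref{basic} we also have $Y^\perp=se^\perp+O(\rho_q)$ and $\int_{|Y|\leq2S}|e^\perp|\,dA\leq CS\log S$. Applying the last display to suitable multiples of $s\gamma$ and $s^2\gamma$, we find
\begin{align}
\int_M\gamma(Y)\,Y^\perp\cdot e^\perp\,dA&=\sigma\int_\R\gamma(se)\,s\,ds+O(\rho_qS\log S),\label{one}\\
\int_M\gamma(Y)\,|Y^\perp|^2\,dA&=\sigma\int_\R\gamma(se)\,s^2\,ds+O(\rho_q^2S^2\log S).\label{two}
\end{align}
Formula \eqref{cauchy} is \eqref{two} applied to a multiple of $\gamma(Y)/|Y|^4$.

For \eqref{drift}, let $r=|Y|$ and $k(r)=\kappa(r/S)/r^2$. Define $l$ by $l'=-r(3k+rk')$ and $l(2S)=0$. A direct computation gives
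\begin{align*}
\dv_M\big(sk(r)Y+l(r)e\big)&=(2k+rk')\,Y^\perp\cdot e^\perp-\frac{k'}{r}\,s|Y^\perp|^2\\
&=\frac{\kappa'(r/S)}{Sr}\,Y^\perp\cdot e^\perp+2\beta(r/S)\,\frac{s|Y^\perp|^2}{r^4}.
\end{align*}
The vector field has compact support and is $O(|\log r|)$ at $q$, so its divergence integrates to zero. We estimate the first term by \eqref{one}. The main term of \eqref{one} vanishes here because the weight is even in $s$, and \eqref{drift} follows.
\end{proof}

\begin{lem}\label{curv}
We have $|K|\leq C\rho^{-4}$. In particular, the measure $\rho^2\Omega$ gives bounded mass to the slabs $\{|t-a|\leq1\}$.
\end{lem}
\begin{proof}
On the graphs this follows from Lemma \ref{graphs}, so it remains to bound $K$ in a fixed tube. Since $\sigma>0$, \eqref{cauchy} provides $S$ and $\epsilon>0$ such that $\mu_q(\{|Y|\geq S/2\})\geq\epsilon$ for all $q$ in a slightly larger tube. The area ratios about such points, at radii less than $S/2$, are therefore at most $2-\epsilon$.

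If $K$ were unbounded, the usual point-picking and rescaling would produce a nonflat proper minimal immersion of density at most $2-\epsilon$. By Lemma \ref{cones}(1) its density is 1. Monotonicity then makes it a plane, a contradiction.
\end{proof}

\begin{lem}\label{cutoff}
Let $r=|X|$. For a large constant $B$, any smooth function on $\R^N$ given by
\begin{align*}
G=\log r-r^{-1/4}-B\rho^{3/2}r^{-2}\qquad(r\geq1)
\end{align*}
is superharmonic on $M$ outside a compact set and satisfies \eqref{cond}.
\end{lem}
\begin{proof}
\underline{Step 1}: $G$ is superharmonic. For a radial function,
\begin{align*}
\Delta_Mg(r)=g''+\frac{g'}r+\Big(\frac{g'}{r}-g''\Big)\frac{|X^\perp|^2}{r^2},
\end{align*}
and $|X^\perp|^2/r^2\leq C\rho^{-2}$ for $r\geq1$ by \eqref{basic}. The Hessian of $\rho^{3/2}$ in $y$ is at least $\frac34\rho^{-1/2}$, and $|\nabla y|^2\geq1$ on $M$. Hence $\Delta_M\rho^{3/2}\geq\frac34\rho^{-1/2}$, and
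\begin{align*}
\Delta_MG\leq C\rho^{-2}r^{-2}-\tfrac1{16}r^{-9/4}-\tfrac34B\rho^{-1/2}r^{-2}+CBr^{-5/2}.
\end{align*}
This is negative if we first fix $B$ large and then take $r$ large.

\underline{Step 2}: an expansion of $P\psi_R-\psi_R$. Let $f(x)=\Psi(\log|x|)$ and $f_R(x)=f(x/R)$ on $\R^N$, and put
\begin{align*}
\mathcal H(x)=\mathrm{p.v.}\int_\R\frac{f(x+se)-f(x)}{s^2}\,ds,\qquad H(\tau)=\mathcal H(\tau e).
\end{align*}
The function $\mathcal H$ is Lipschitz. We claim that for large $R$ and all $q$,
\begin{align}\label{expand}
P\psi_R(q)-\psi_R(q)=\frac{\sigma}{\pi R}H(t_q/R)+O\big(\rho_q^2R^{-5/4}\log R\big).
\end{align}

On $\R^N$, the difference $\psi_R-f_R$ is $O(R^{-1/4})$ and has Lipschitz constant $O(R^{-5/4})$. By \eqref{cauchy}, $\mu_q(\{S\leq|Y|\leq2S\})\leq C\rho_q^2/S$, so $\int\min\{|Y|,R\}\,d\mu_q\leq C\rho_q^2\log R$. It therefore suffices to prove \eqref{expand} with $f_R$ in place of $\psi_R$.

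Let $\delta(Y)=f_R(X(q)+Y)-f_R(X(q))$. Since $\mu_q$ has mass one, $Pf_R(q)-f_R(q)=\int\delta(Y)\,d\mu_q$. Put $S_k=2^kR^{1/3}$, and split this integral by the partition of unity
\begin{align*}
\beta_0=\beta(|Y|/S_0),\qquad\beta_k=\beta(|Y|/S_k)-\beta(|Y|/S_{k-1})\quad(k\geq1).
\end{align*}
The $y$-derivatives of $f_R$ vanish on the axis, so
\begin{align*}
\delta(Y)=\partial_ef_R(X(q))\,s+O\big(R^{-2}(\rho_q|Y|+|Y|^2)\big).
\end{align*}
By \eqref{drift}, the term $k=0$ is $O(\rho_qR^{-4/3}\log R)$.

For $k\geq1$, the function $\beta_k\delta$ is $O(S_k/R)$ and has Lipschitz constant $O(1/R)$. So \eqref{cauchy} applies to it with an error $O(\rho_q^2R^{-1}S_k^{-1}\log S_k)$. These errors add up to $O(\rho_q^2R^{-4/3}\log R)$. The main terms add up to
\begin{align*}
\frac\sigma\pi\int_\R\big(1-\beta(|s|/S_0)\big)\delta(se)\,\frac{ds}{s^2}=\frac{\sigma}{\pi R}\mathcal H(X(q)/R)+O(S_0R^{-2}).
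\end{align*}
Finally, $\mathcal H(X(q)/R)=H(t_q/R)+O(\rho_q/R)$. This proves \eqref{expand}.

\underline{Step 3}: integration. The function $H$ is even and $O((1+\tau^2)^{-1})$. Its integral is zero, as one sees from its Fourier transform.

Suppose that $|t_q|\geq R^{7/6}$. Since $\psi_R$ is supported in $B_{3R}$, we have $\psi_R(q)=0$, and \eqref{basic} gives
\begin{align*}
P\psi_R(q)\leq Ct_q^{-4}\int_{M\cap B_{3R}}\big(t_q^2|e^\perp|^2+\rho_q^2\big)\,dA\leq C\rho_q^2R\,t_q^{-2}.
\end{align*}
The same bound holds for $R^{-1}|H(t_q/R)|$. We use these bounds for $|t_q|\geq R^{7/6}$ and \eqref{expand} for the remaining $q$. By Lemma \ref{curv},
\begin{align}\label{Iexp}
I(\psi_R)=\frac{\sigma}{\pi R}\int_MH(t/R)\,\Omega+O\big(R^{-1/12}\log R\big).
\end{align}
The properties of $H$ give $|\int_0^xH|\leq Cx/(1+x^2)$ for $x\geq0$. Hence
\begin{align*}
\Big|\int_{R_0}^RH(t/s)\,\frac{ds}{s^2}\Big|=\frac1{|t|}\Big|\int_{|t|/R}^{|t|/R_0}H\Big|\leq\frac{CR_0}{R_0^2+t^2}+\frac{CR}{R^2+t^2}.
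\end{align*}
By Lemma \ref{curv}, the integral of the right side against $\Omega$ is bounded independently of $R$. With \eqref{Iexp}, this proves \eqref{cond}.
\end{proof}

\section{\textbf{Classification}}\label{class}
We start with finite total curvature. By Chern and Osserman \cite{CO}, in this case $\Sigma=\overline\Sigma\setminus\{p_1,\dots,p_k\}$ with $\overline\Sigma$ compact, and $\phi$ has a pole of order $m_i+1\geq2$ at $p_i$. The immersion is proper, with density $\sum m_i$.

\begin{thm}\label{finite}
A complete connected orientable minimal surface in $\R^N$ with finite total curvature and density two has genus zero. Up to similarity, it is a hyperbola, the parabola or a Hoffman--Osserman annulus. In particular, there is no such surface of positive genus with two embedded planar ends.
\end{thm}
\begin{proof}
Let $g$ be the genus of $\overline\Sigma$.

\underline{Case (i)}: $Q\not\equiv0$. Let $v_i$ be the leading coefficient of $\phi$ at $p_i$. Suppose that $v_i\cdot\phi\equiv0$, and let $Z$ be the corresponding map of Lemma \ref{split}. The projection removes the leading term of $X$ at $p_i$. So, up to logarithms, the orders of growth of $Z$ at the punctures add up to at most 1. Hence $dd^c\log|Z-Z(q)|$ has mass at most 1 on $\Sigma$, and $Z$ is planar by \eqref{jensen}. This contradicts Lemma \ref{split}. Thus $X$ is nondegenerate at infinity.

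Take $G=-\log|\zeta_i|$ near $p_i$, where $\zeta_i$ is a local coordinate. Since $\Omega$ is finite, $I(\psi_R)\to0$ by dominated convergence, so Proposition \ref{rigid} applies. There are no periods, because $\Omega$ is finite and nonzero. For generic $p$, the form $Q(p,\cdot)$ on $\overline\Sigma$ therefore has a single double zero, and poles of order exactly $m_i+1$. Thus $2g-2=2-(2+k)$, which forces $g=0$ and $k=2$.

\underline{Case (ii)}: $Q\equiv0$. The values of $\phi$ span a totally isotropic subspace $W\subset\C^N$. The integrals of $\phi$ over closed curves lie in $W$ and are purely imaginary, so they vanish. Hence, after a translation, $X=\re F$ with $F$ meromorphic and $W$-valued. The polar divisor of $F$ has degree two, and $\dim W\geq2$ because $M$ is not a plane. Some linear combination of the components of $F$ then has exactly one simple pole, so $g=0$.

It remains to identify the surface. If $k=2$, place the ends at $0$ and $\infty$. Then $X$ has the form \eqref{HOeq}, where now $b=0$ is allowed. If $b=0$, the vectors $u,v$ span a totally isotropic plane. Choose a Hermitian orthogonal basis $f_1,f_2$ of this plane with $|f_j|^2=2$ and $f_1$ parallel to $u$. The map $(z,w)\mapsto\re(zf_1+wf_2)$ is an isometry from $\C^2$, and in these coordinates $M$ is a hyperbola.

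If $k=1$, we are in Case (ii), and $X=\re(u\zeta^2+v\zeta)$ up to a constant. After translating $\zeta$, the vectors $u$ and $v$ are Hermitian orthogonal, and $M$ is the parabola.
\end{proof}

\begin{rmk}\label{genus}
A properly immersed minimal surface of density two has finite total curvature if it has at least two ends \cite[Theorem 1.1]{Zh}, and also if it has finite topology \cite{Ch}. So Theorem \ref{finite} covers every orientable surface of density two and finite genus.
\end{rmk}

Before the main theorem, we record the structure of periodic surfaces.

\begin{lem}\label{periodic}
Suppose that $\Theta(M)=2$ and that $2\pi e$ is a period, where $|e|=1$. Then the quotient of $\Sigma$ by this period is a compact Riemann surface $\overline\Sigma$ with four punctures. At these, $\phi$ has simple poles with residues $a_j=-u_j-i\varepsilon_je$, where the $u_j$ are as in \eqref{half} and $\varepsilon_j=\pm1$. Moreover, $M$ has planar asymptotics.
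\end{lem}
\begin{proof}
Every tangent cone is invariant along $e$. Suppose that $r_k^{-1}M$ converges to a double plane. Choose $n$ orthogonal to that plane such that $h=X\cdot n$ is nonconstant. On the quotient, $(h-c)_+$ is subharmonic with nonzero Laplacian for a suitable $c$. Testing with a cutoff function of $|y|/r_k$, we obtain
\begin{align*}
0<c_0\leq\frac C{r_k}\int_{(M/2\pi\mathbb{Z}e)\cap\{|y|\leq2r_k\}}|\nabla h|\leq\frac{C}{r_k^2}\int_{M\cap B_{3r_k}}|\nabla h|.
\end{align*}
The right side tends to zero by varifold convergence, a contradiction. By Lemma \ref{cones}, every tangent cone consists of four distinct half-planes.

By Allard's theorem and periodicity, outside a compact set the quotient consists of four annuli. Each has period $\pm2\pi e$, and $|K|\leq C|y|^{-2}$ on them. The area of the quotient grows linearly, so its total curvature is finite. The argument of \cite{CO} uses only $\phi$ and the metric, so it shows that the ends are punctures at which $\phi$ has poles. These poles are simple because the area growth is linear.

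Near a puncture, $X=\re(a_j\log\zeta)+O(1)$, where $a_j$ is null and $\im a_j=\pm e$. This gives the stated form of $a_j$, and shows that $M$ lies within bounded distance of the four half-planes.
\end{proof}

\begin{thm}\label{main}
Let $M\subset\R^N$ be a connected, orientable, properly immersed minimal surface with density two and planar asymptotics. Then, up to similarity, $M$ is a hyperbola or a Scherk tower \eqref{scherk}. If its tangent cone is a union of two planes, then $M$ is a hyperbola or Scherk's singly periodic surface in $\R^3$.
\end{thm}
\begin{proof}
If the total curvature is finite, $M$ is a hyperbola by Theorem \ref{finite}. So assume that it is infinite, and let $\cone$ be a tangent cone at bounded distance from $M$.

If $\cone$ were a double plane, the normal coordinates would be bounded, hence constant. If $\cone$ were two planes meeting only at $0$, the argument of Lemma \ref{graphs} would give $|K|\leq C|X|^{-4}$ at infinity, so the total curvature would be finite. Thus $\cone$ consists of four distinct half-planes.

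By Lemmas \ref{graphs} and \ref{cutoff}, Proposition \ref{rigid} applies. By Lemma \ref{identity}(2), $E\neq0$, so $M$ has a period. All periods preserve $\cone$, so they are parallel to $e$. Together with $0$ they form a group, which is discrete because $e^\perp\not\equiv0$. After scaling, this group is $2\pi\mathbb Ze$.

Let $\overline\Sigma$ be as in Lemma \ref{periodic}, with genus $g$. By Proposition \ref{rigid}, the form $Q(p,\cdot)$ descends to a form on the quotient with a single zero, of order two. By nondegeneracy at infinity, $a_j\cdot\phi\not\equiv0$. So for generic $p$ this form has four simple poles, and $2g-2=2-4$. Hence $g=0$.

The residues add up to zero, so we may label the ends with $\varepsilon_j=(-1)^j$. Place them at $\zeta_1=0$, $\zeta_2$, $\zeta_3=1$ and $\zeta_4=\infty$. Then
\begin{align}\label{data}
\phi=\sum_{j=1}^3\frac{a_j\,d\zeta}{\zeta-\zeta_j}.
\end{align}
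The residue of $\phi\cdot\phi/d\zeta^2$ at $0$ must vanish, which gives
\begin{align*}
\zeta_2=-\frac{a_1\cdot a_2}{a_1\cdot a_3}=\frac{1+u_1\cdot u_2}{1-u_1\cdot u_3}.
\end{align*}
The conditions $\zeta_2\neq0$ and $\zeta_2\neq1$ say that $u_1\neq-u_2$ and $u_1\neq-u_4$. Integrating \eqref{data} gives \eqref{scherk}. Finally, these two conditions leave $u_3=-u_1$ as the only way for the four half-planes to form two planes.
\end{proof}

\begin{cor}\label{MWcor}
A connected, orientable, properly immersed minimal surface in $\R^N$ that is invariant under a nontrivial translation and has density less than three is a plane or, up to similarity, a Scherk tower.
\end{cor}
\begin{proof}
By Lemma \ref{cones}(2), the density is 1 or 2. In the first case the surface is a plane. In the second, the translation or its square is a period, and Lemma \ref{periodic} and Theorem \ref{main} apply.
\end{proof}

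\begin{rmk}\label{open}
We expect the conics, the Hoffman--Osserman annuli and the Scherk towers to be the only connected orientable minimal surfaces of density two. For $N=3$ this is the theorem of Bi \cite{Bi}. By Remark \ref{genus} and Theorem \ref{main}, any further example has one end and infinite genus, and its distance from each of its tangent cones is unbounded. We have not excluded such a surface for $N\geq4$.
\end{rmk}

\section{\textbf{Examples of infinite genus in $\R^4$}}\label{examples}
We finish by checking that every surface \eqref{scherk} occurs in Theorem \ref{main}.

\begin{prop}
Each Scherk tower is a connected, orientable, properly embedded minimal surface with density two and planar asymptotics.
\end{prop}
\begin{proof}
The vectors $u_1+u_2$, $u_1+u_4$ and $u_1+u_3$ are mutually orthogonal. So in suitable coordinates on $e^\perp$ we have
\begin{align*}
u_1=(a,b,c),\quad u_2=(a,-b,-c),\quad u_3=(-a,-b,c),\quad u_4=(-a,b,-c),
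\end{align*}
with $a^2+b^2+c^2=1$ and $ab\neq0$. Then $\zeta_2=a^2/(a^2+b^2)$. For $a_j=-u_j-i(-1)^je$ we get
\begin{align*}
a_j\cdot a_j=0,\qquad a_1\cdot a_2=2a^2,\qquad a_2\cdot a_3=2b^2,\qquad a_1\cdot a_3=-2(a^2+b^2).
\end{align*}
It follows that the form \eqref{data} satisfies $\phi\cdot\phi=0$.

If $\phi$ had a zero, the Gauss map would have degree at most one. Its image would lie in a totally isotropic subspace, contrary to $a_1\cdot a_2\neq0$. So \eqref{scherk} is a minimal immersion of a connected infinite cyclic cover of the four-punctured sphere. Its four ends in the quotient are asymptotic to translates of the half-planes $H_j$. Hence it is proper, with density two and planar asymptotics, and it is embedded by monotonicity.
\end{proof}

Up to similarity the towers form a two-parameter family, and those with $c\neq0$ span $\R^4$. They arise from Scherk's data $(\phi_1,\phi_2,\phi_3)$, where $\phi_3$ corresponds to the direction of the period, as
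\begin{align*}
(\phi_1,\ \phi_2,\ \cosh\theta\,\phi_3,\ i\sinh\theta\,\phi_3).
\end{align*}
This is a known way of deforming minimal surfaces from $\R^3$ into $\R^4$; see \cite{HL} and the references there. The bound on the density in our results cannot be raised, since \cite{L1} contains embedded minimal tori in $\R^4$ with three embedded planar ends.

\end{document}
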